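\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\G{\mathbb G}\def\U{\mathbb U}\def\A{\mathbb A}\def\K{\mathbb K}
\def\cH{\mathcal H}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{question}[prop]{Question}

\begin{document}
\title{An open set of complex H\'enon maps with infinitely many sinks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a nonempty open set of dissipative H\'enon maps of $\C^2$, of large degree, in which every map has infinitely many sinks. The Jacobian can be taken near any point of the punctured unit disc, and the conclusion survives all small holomorphic perturbations. Hence finiteness of attractors is neither dense nor of full measure among polynomial automorphisms of $\C^2$. This disproves the complex version of the finitude conjectures of Palis.
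\end{abstract}

\section*{}
A polynomial in one variable has finitely many attracting cycles, since each of them attracts a critical point. In dimension two, Newhouse \cite{Ne74} found open sets of dissipative diffeomorphisms in which a Baire generic map has infinitely many sinks. Palis \cite{Pa00} conjectured that this is nevertheless exceptional: systems with finitely many attractors should be dense, and of full measure in typical families. For sinks which visit the tangency a bounded number of times, this is supported by \cite{TY86,GK07}.

Using parablenders, Berger \cite{Be16,Be17} obtained locally generic finitely smooth \emph{families} with infinitely many sinks at every parameter, for surface endomorphisms and for diffeomorphisms in dimension at least $3$. After \cite{BCP}, Berger and Biebler \cite{BB26} reached generic $C^\infty$ families of surface endomorphisms. These theorems rest on Baire category and on localized perturbations, and they do not apply to dissipative diffeomorphisms in dimension two. There, Mints and Turaev \cite{MT26} obtain a dense set of special families. Two of the problems left open in \cite{BB26} are typicality in the analytic category, and positive measure for an open set of families.

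For the complex H\'enon maps
\[f(x,y)=(p(x)-by,\;x),\qquad p\in\C[x],\quad 0<|b|<1,\]
Buzzard \cite{Bu97} proved the analogue of Newhouse's theorem among polynomial automorphisms of large degree; see \cite{DL15} for the Palis programme in this setting. Infinitely many sinks are also known to persist along certain submanifolds of positive codimension \cite{BMP,MPT}. We show that they can occur on an open set.

\begin{theo}\label{A}
Let $0<|b_0|<1$. There are a H\'enon map $f_0$ with Jacobian arbitrarily close to $b_0$, a ball $\mathbb B\subset\C^2$ and $\epsilon>0$ such that every holomorphic map $f\colon\mathbb B\to\C^2$ with $\sup_{\mathbb B}|f-f_0|<\epsilon$ has infinitely many sinks.
\end{theo}

Adding a small monomial to $p$ gives:

\begin{coro}\label{B}
For every large $d$, the space of H\'enon maps of degree $d$ contains a nonempty open set of dissipative maps which all have infinitely many sinks.
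\end{coro}

Every family in this set, generic or not, has infinitely many sinks at every parameter. The set has positive Lebesgue measure and contains maps with coefficients in $\Q(i)$.

The proof does not settle the real case. Lemmas \ref{interp}--\ref{rigid} fail over $\mathbb R$, where compositions of quadratic maps have negative Schwarzian derivative. It also gives no useful bound on the degree.

\begin{question}
Is there an open set of area contracting diffeomorphisms of a real surface with infinitely many sinks? Does Corollary \ref{B} hold for $d=2$?
\end{question}

Several ideas are borrowed. Quadratic maps arise from tangencies as in \cite{PT93}, and long compositions of them are used to approximate arbitrary maps in the spirit of \cite{Tu03}. Passing from a piecewise defined model to an automorphism by Runge's theorem follows \cite{Bu97}. A system that simulates a more reliable copy of itself is the idea of G\'acs \cite{Ga86} for cellular automata; see also \cite{DRS12}. Cancelling systematic errors by composing the faulty operations themselves is the principle of composite pulses \cite{BHC04}.

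\section*{Plan of the proof}
\paragraph{Excursions and the program}
An \emph{excursion} is a piece of orbit which passes $2q$ times near a saddle and then through a fold. It acts as a quadratic map, and the lengths of the passages can be read from its critical value (\S\ref{sec:exc}). We regard these lengths as the state of a finite machine. Suppose that a long iterate of $f$ acts as a piecewise affine map, the \emph{program}, which sends the critical value of each state near the critical point of the next (\S\ref{sec:prog}). Then $f$ realizes a long composition of maps $y^2+c$ with prescribed constants. With $q$ registers of $B$ values there are about $B^{q-4}$ states to use, while the program is described by $B^{O(1)}$ data, with an exponent independent of $q$. This leaves room for the composition to spell out a new copy of the program, adapted to longer excursions.

\paragraph{Cancellation of the errors}
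The program is only realized approximately, and the copy must be more accurate than the original. The same pieces of the program are visited many times, so their errors can be made to cancel. The algebra is in \S\ref{sec:alg}, and it is applied three times in \S\ref{sec:err}. A fast counter cancels all errors except those made while reading this counter, and those in the stored constants. A slow counter cancels the former. Words with integer structure cancel the latter. Additional excursions measure the data of the saddle, which depend on $f$.

\paragraph{Reproduction}
In \S\ref{sec:proof} we check that the program can describe itself, and we construct the first copy by Runge's theorem. Its existence is an open condition. It implies the existence of all further copies, and each of them carries a sink.

\section{Compositions of quadratic maps}\label{sec:alg}
A \emph{word} is a finite composition of given maps, its \emph{letters}. In a \emph{quadratic word} the letters are translations and $x\mapsto x^2$.

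\begin{lemm}\label{interp}
Let $p_1,\dots,p_n\in\C$ be distinct and let $g_i$ be a $D$-jet at $p_i$ with nonzero derivative. Some quadratic word of length at most $C(D)n$ has these jets, and the map from its translation constants to its jets is a submersion there.
\end{lemm}
\begin{proof}
Put $d=n(D+1)$, $W_0=x$ and $W_{k+1}=(W_k+c_k)^2$. The derivative of the final word $W$ with respect to $c_k$ is $W'/W_k'$, and $1/W'_{k+1}=1/(2(W_k+c_k)W_k')$. For generic constants, $W_k$ has distinct values and nonzero derivatives at the $p_i$. The functions $c\mapsto(W_k(p_i)+c)^{-m}$ are linearly independent, so the jets of $1/(W_k+c)$ span $\C^d$ as $c$ varies. Thus each generic $c_k$ raises the rank, until it equals $d$. The tuples of jets attained submersively therefore contain a dense Zariski open set.

Suppose the values $g_i(p_i)$ are distinct. The same argument, for $Y_0=(g_i)$ and $Y_{k+1}=\sqrt{Y_k-c_k}$, shows that an open set of tuples can be sent to $(g_i)$ by words of length $O(d)$. The two sets meet, which proves this case. In general write $g_i=Y_i^{2^m}+c$ with $2^m\ge n$, choosing roots with distinct nonzero values.
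\end{proof}

\paragraph{Germs depending on errors}
Let $e=(e_1,\dots,e_d)$ be variables, let $N\ge4$, and let $\A$ be a ring in which $(N+1)!$ is invertible. Let $\G(\A)$ be the group, under composition in $u$, of those $g\in\A[e,u]/(e,u)^N$ with no constant term whose \emph{slope} $\partial_ug(0,0)$ is invertible. The subgroup $\U(\A)$ of slope $1$ is nilpotent. Every monomial vector field in its Lie algebra is a bracket, up to a unit, except $e_i\partial_u$, $u^2\partial_u$ and $u^3\partial_u$. So the abelianization $\bar\U$ has three components:
\begin{itemize}
\item the \emph{offset}, which is the linear part of $g(e,0)$;
\item the nonlinearity $g''/g'$ at the origin;
\item the Schwarzian derivative at the origin.
\end{itemize}
Conjugation by dilations acts on them with weights $1,-1,-2$.

\begin{lemm}\label{filter}
Let $\K$ be algebraically closed of characteristic $0$. Let $\cH$ be a finite dimensional, shift invariant space of sequences $h=(h_t)_{t\in\Z}$ in $\K[x,c]$, with linear coordinates $e$. Assume that one of the following holds on all of $\cH$:
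\[(\alpha)\ \ h_t\text{ does not depend on }c\text{ and }h_t'(0)=0;\qquad\qquad(\beta)\ \ h_t(0,c)=0.\]
Put $F_t(x)=x^2+c_t+h_t(x,c_t)$. There is $L_0$, depending only on $\dim\cH$ and $N$, with the following property. For all $t_0$, all $L\ge L_0$, and $g\in\G(\K)$ or $g=u^2$, there are $c_t\in\K$ such that
\[F_{t_0+L-1}\circ\dots\circ F_{t_0}(1+u)=1+g\mod(e,u)^N.\]
If $g\in\G(\K)$, they can be chosen so that the left side is a submersive function of $(c_t)$.
\end{lemm}
\begin{proof}
Let $S$ be the shift. Choose a prime $\ell\ge5$, bounded in terms of $\dim\cH$, such that $S^\ell$ and $S$ have the same eigenvectors. A \emph{loop} is a sequence of nonzero points $a_0=1,a_1,\dots,a_\ell=1$, with $c_t=a_{t+1}-a_t^2$. Loops define an irreducible constructible subset $X$ of the coset $\G S^\ell$ in $\G\rtimes\langle S\rangle$, and concatenation corresponds to multiplication.

Let $Z_k$ be the Zariski closure of $X^k$. For some $k\le\dim\G+1$ we have $\dim Z_k=\dim Z_{k+1}$, so $xZ_k=Z_{k+1}=Z_kx$ for all $x\in X$. The left stabilizer $H$ of $Z_k$ is then normalized by $X$ and contains $X^{-1}X$. Hence $Z_k=Hx^k$, and $H$ is connected.

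We claim that $H=\G$. The slope is not constant on $X$, so $H$ surjects onto $\K^*$. The image of $H\cap\U$ in $\bar\U$ is thus the sum of its weight components, and it is $S^\ell$-invariant. It suffices to show that it is all of $\bar\U$. If not, divide by an invariant hyperplane containing it. We get an action on an affine line in which $H$ acts nontrivially and without translations. So $H$ has a unique fixed point $v$, and all loops fix $v$.

For the weights $-1$ and $-2$ this is impossible: as $a_{\ell-1}\to0$ the slope tends to $0$, while the nonlinearity and the Schwarzian have poles. For the weight $1$, the hyperplane corresponds to an eigenvector $h\ne0$ of $S$, and the recursion
\[v_0=v,\qquad v_{t+1}=2a_tv_t+h_t(a_t,a_{t+1}-a_t^2)\]
ends with a constant $v_\ell$. Solving it forwards and backwards shows that $v_t$ is a polynomial in $a_t$ alone. Thus $h_t(a,a'-a^2)=v_{t+1}(a')-2av_t(a)$ for $t=1,2,3$. Under $(\beta)$, putting $a=0$ gives $v_2=v_3=0$. Under $(\alpha)$, the polynomials $v_2,v_3,v_4$ are constant, and the coefficient of $a$ gives $v_2=v_3=0$. In both cases $h_2=0$, so $h=0$. This contradiction proves the claim.

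Now $X^k$ contains a dense open set of regular values in its coset. So every element of the next coset $\G S^{2k\ell}$ is attained submersively by $2k$ loops. Additional steps are absorbed by changing the target, and varying the last constant moves the constant term. Finally, by the formal Morse lemma, a step from $0$ to $1$ has the form $1+v(e)+g_1^2$ with $g_1\in\G$. Composing on both sides with words already constructed gives $1+u^2$.
\end{proof}

In this lemma the constants $c_t$ must be exact. The next one needs no exact constant. Given $D$ and $N$, put $N_1=2^D+N+7$ and $\A=\Z[i,1/N_1!]$. The \emph{basic gates} are
\[z,\qquad z\pm1,\qquad z^2,\qquad\kappa z\quad\big(\kappa=i,\ (1+i)^{\pm1},\text{ or }p^{\pm1}\text{ with }p\le N_1\text{ prime}\big).\]
We also allow finitely many gates $z+v$, where $v$ is a variable. To each gate we add its own error, a polynomial of degree at most $D$ with indeterminate coefficients. We normalize these: $z+1$ has no error, and the errors of $iz$ and of $z+v$ vanish at $0$. Let $e$ list the variables $v$ and the coefficients of the errors.

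\begin{lemm}\label{rigid}
Every element of $\U(\A)$, and each of $2u$ and $u^2$, is the germ at $0$ of a word in these faulty gates. The identity is realized with every large length. The same holds after adding to $e$:
\begin{enumerate}[$(i)$]
\item variables $w$, with letters $u+w$ used only at the origin; or
\item the coefficients of two polynomials $e_G,e_C$ of degree at most $D$, with the three letters $(\mathrm{id}+e_G)\circ a\circ(\mathrm{id}+e_C)$, for $a(z)=z,\ z+1,\ 2z$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\Sigma$ be the semigroup of germs of words which lie in $\U$, and $\bar\Sigma$ its image in $\bar\U$. Let $I$ be the gate $iz$. For $w\in\Sigma$ the word $(wI)^4$ has image $0$, since no weight is divisible by $4$. So $\bar\Sigma$ is a group. It is stable under the triples $(\kappa,\kappa^{-1},\kappa^{-2})$, which generate the ring $\A^3$. Hence it is the sum of three $\A$-modules. The word $((1+u)^2-1)/2$ shows that the last two are full.

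We now compute offsets modulo the first module, using only words whose slope is a product of the $\kappa$'s. If $w$ fixes $0$ when $e=0$, then $wI$ and $Iw$ have the same slope, and so the same offset. As $i-1$ is a unit, $w$ has offset $0$. It follows that the offset of a word sending $0$ to $z\in\Z[i]$ is a function $o(z)$. For a gate $g$ with first order error $h_g$, where $v$ is included in $h_{z+v}$, we have
\[o(g(z))=g'(z)\,o(z)+h_g(z).\]
Since $o(z+1)=o(z)$, the function $o$ vanishes on $\Z$. By interpolation $h_{2z}=0$. Next $o(in)=h_{iz}(n)$, so $h_{iz}(2n)=2h_{iz}(n)$ and $h_{iz}=\alpha z$. Then $0=o(-n)=2i\alpha n$. Thus $o=0$ on $\Z[i]$, and interpolation gives $h_g=0$ for all gates. In case $(ii)$ we get
\[e_G+e_C=e_G(z+1)+e_C=e_G(2z)+2e_C=0,\]
so $e_G=e_C=0$. Case $(i)$ is immediate. In all cases $\bar\Sigma=\bar\U$.

A standard induction on the nilpotency class gives $\Sigma=\U$. Let $Y$ be the last term of the lower central series, and assume that $\Sigma$ surjects onto $\U/Y$. Take $a,b\in\Sigma$ with $[a,b]\in Y$, and inverses $a',b'\in\Sigma$ modulo $Y$. Then $a^nb^na'^nb'^n=[a,b]^{n^2}y^n$ for a fixed $y\in Y$. So $\Sigma\cap Y$ positively spans the finite dimensional space $Y\otimes\Q$, and is therefore a group. Hence $\Sigma$ is a group, and it equals $\U$ because it surjects onto $\bar\U$. The germs $2u$ and $u^2$ are obtained by correcting the corresponding gates, using the Morse lemma for the second.

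Let $n$ be the greatest common divisor of the lengths of the identity words. Length defines a homomorphism $\bar\U\to\Z/n$. The word $I^4$ shows that $n$ divides $4$, so this homomorphism is trivial, $\bar\U$ being $2$-divisible. The gate $z$ has length $1$, so $n=1$.
\end{proof}

\section{Excursions near a saddle, and notations}\label{sec:exc}
\paragraph{The model}
Take algebraically independent $\sigma,\lambda$ with $b=\sigma\lambda$ close to $b_0$ and $|\sigma|$ large. Define $p$ by
\[(\sigma+\lambda)x\ \text{ for }|x|<\tfrac12,\qquad 2\lambda+x-1\ \text{ near }1,\qquad 3+\lambda x+(x-2)^2\ \text{ near }2.\]
The origin is a saddle with unstable direction $(1,1/\sigma)$ and stable direction $(\lambda,1)$. The point $(1,1/\sigma)$ is a transverse homoclinic point, with image $(\lambda,1)$. Near $(2,2/\sigma)$ the unstable manifold is sent to the parabola $x=3+(y-2)^2$. From now on $f$ is holomorphic and close to this model for $|y|<10$, and $\sigma,\lambda$ are the multipliers of its saddle. The rest of $p$ is chosen in \S\ref{sec:start}; we will have $|\det Df|<1$ along all orbits considered.

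\paragraph{Scales}
Let $m_{k+20}=m_k+m_{k+1}$, where $m_0,\dots,m_{19}$ are large integers in nearly geometric progression of ratio $\varrho=1.036\dots$, the positive root of $\varrho^{20}=\varrho+1$. At \emph{level} $k$ we put, for $0\le i<20$,
\[\gamma_i=\lambda^{m_{k+i}},\quad\gamma'_i=\sigma^{-m_{k+i}},\quad\delta=\prod\gamma_i^{\,j},\quad\delta'=\prod\gamma_i'^{\,j},\quad\theta=\delta^J=\lambda^M,\quad\eta=|\theta|^E.\]
The subscript $+$ refers to level $k+1$. Thus $\delta_+=\delta\gamma_1^j$ and $\eta^{1.037}<\eta_+<\eta^{1.035}$. The integers of the construction are chosen in the order
\begin{equation}\label{order}
q,\quad E,\quad R,\quad J=4000R,\quad D=250EJ,\quad r,r',\quad j,\quad L_1,L_2,\quad B,\quad m_0 .
\end{equation}
None depends on $k$. Constants in $O(\cdot)$ may depend on all of them except $m_0$. We take $|\sigma|$ so large that $|b|^{2q}>|\lambda|^{1/100}$.

We write $C_q$ for constants depending only on $q$, and $O^*(x)$ for $O(|\theta|^{-C_q}x)$. We choose $E$ so that the finitely many such losses below are smaller than $\eta^{-1/10}$. A quantity is \emph{negligible} if it is $O^*(\eta^{50})$. Note that $|\delta|^{D/5}=\eta^{50}$.

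\paragraph{Excursions}
Let $Z$ be a small bidisc about $(3,2)$. A pair of \emph{charts} at level $k$ consists of the following.
\begin{itemize}
\item A holomorphic function $\pi$ on a vertical strip $\{|\pi|<|\theta|^{-1/100}\}$ of $Z$, with $\theta\,d\pi$ close to $dx$. Its critical value on the folded unstable manifold is $O(\theta)$.
\item A holomorphic curve $\iota$ near $(4\lambda,4)$, defined on the unit disc, whose derivative is relatively close to $\sigma^{-2qM}\theta^{1/2-2q}(1,1)$. It meets the stable manifold at a parameter $O(\theta)$.
\end{itemize}
Let $n\in\Z^{2q}$ and $|n|=\sum n_i$. The \emph{excursion} $n$ starts on $\iota$ and makes $2q$ passages near the saddle, of lengths $M+n_1,\dots,M+n_{2q}$, separated by visits to the transverse homoclinic point. It then goes through the fold into $Z$. Read in the charts, it is a function $F_n$ of one variable. The vector $n$ will be bounded, except that $n_2$ may be \emph{lengthened} by some $jm_{k+i}$.

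Consider monomials in the quantities $\sigma^{-n_i}$ and $\lambda^{n_i}$. A monomial has \emph{rank} $i$ if the first index occurring in it is $2i-1$ or $2i$. The monomial $1$ has rank $q$.

\begin{prop}\label{expansion}
Up to $O(\eta^{100})$, for $|w|\le1$,
\[F_n\big(X(n)+\sigma^{-|n|}\theta^{2q}w\big)=V(n)+w^2\big(K+\kappa_n(w)\big),\]
\[V(n)=\sum_{i=1}^q\theta^{2(q-i)}\big(a_i\lambda^{n_{2i}+\dots+n_{2q}}+\theta^{1/400}V_i(n)\big),\qquad X(n)=\theta^{1/400}V_0(n).\]
Here $V_0,\dots,V_q$ are polynomials in the $\sigma^{-n_i},\lambda^{n_i}$, and $\kappa$ is a polynomial in these and $w$ without constant term. Their degrees are bounded in terms of $q,E$, and their coefficients are $O(\theta^{1/400})$. For $i\ge1$, all monomials of $V_i$ have rank $i$. The numbers $K,a_1,\dots,a_q$ are close to nonzero constants of the model.
\end{prop}
The proof is in Appendix \ref{app}. The \emph{parameter} $P$ of the level consists of the \emph{principal} entries $\sigma,\lambda,K,a_i$, and the \emph{small} entries: the $\gamma_i$, the $\gamma_i'$ and the coefficients of the $V_i$. The functions $V$ and $X$ are determined by $P$.

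Given an approximation $\hat P$ of $P$, let $\hat V_*,\hat X_*$ be the constant terms of $\hat V,\hat X$. The formulas
\begin{equation}\label{rescale}
\pi_+=\hat\gamma_1^{-jJ}(\pi-\hat V_*),\qquad\iota_+(x)=\iota\big(\hat X_*+(\hat\gamma_1'^{\,2q}\hat\gamma_1^{1/2-2q})^{jJ}x\big)
\end{equation}
define charts at level $k+1$. Their domains correspond to discs of radius less than $|\theta|^{1/100}$ in the old charts. We denote their parameter by $U(P,\hat P)$. It is computed by multiplying each $\lambda^{n_i}$ by $\gamma_1^{jJ}$ and each $\sigma^{-n_i}$ by $\gamma_1'^{\,jJ}$, and then applying \eqref{rescale}. So $U$ is given by integer polynomials divided by monomials in the $\gamma_i,\gamma_i',\hat\gamma_i,\hat\gamma_i'$ of modulus at least $|\theta|^{C_q}$. The principal entries of $U(P,P)$ are those of $P$.

\section{The program}\label{sec:prog}
The program is built from an approximate parameter $\hat P$. From here on, $\sigma,\delta,V,X,\dots$ denote values at $\hat P$. The true value of a quantity minus this value is denoted by $\Delta$.

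\subsection{Stages}
A quantity is \emph{admissible} if it is a polynomial in the small entries and in $\delta^2/\delta'$, with coefficients holomorphic in the principal entries and in finitely many \emph{auxiliary constants}. The last two kinds of variables stay near fixed base values. The \emph{reduction} of the quantity is its constant coefficient at these values.

\begin{defi}
A \emph{stage} is a map defined on finitely many discs $|x-p|<|\delta|^{1/2}$, its \emph{pieces}, by $x\mapsto\beta_p+\alpha_p(x-p)$. The numbers $p,\beta_p$ are admissible and the centres have distinct reductions. Each slope $\alpha_p$ is a power of $\delta^{-1}$, times a monomial in the $\gamma_i^j,\gamma_i'^{\,j}$, times an admissible number with nonzero reduction. Each factor has modulus between $|\theta|^{C_q}$ and $|\theta|^{-C_q}$.
\end{defi}

We think of $x=d_0+d_1\delta+d_2\delta^2+\dots+w$ as a string of \emph{digits}, taken from finite subsets of $\C$, followed by a much smaller \emph{remainder} $w$. A stage centred at the possible values of $d_0$ \emph{reads} this digit. It can erase it, shift the rest forward by a power of $\delta^{-1}$, and write digits depending on $d_0$ at blank places. It can also pass finite information to the next stage, by adding a generic offset to the next digit. Stages thus implement a finite automaton working on a queue. A \emph{sweep} reads all digits once and rewrites them at the back.

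We also use \emph{lookups}. A lookup of depth $\nu$ is defined on the discs of radius $|\delta|^{\nu-1/2}$ about the \emph{addresses} $d_0+\dots+d_{\nu-1}\delta^{\nu-1}$. On each it is a translation by a number $O(\delta^\nu)$ depending on the address. It may have further pieces, on which it is the identity. We count lookups among the stages.

The next lemma multiplies functions of different digits without ever reading two digits together.

\begin{lemm}\label{product}
There is $R_0=R_0(q)$ with the following property. Let $Y$ be a string of at most $q$ digits $x_i$, and let $\alpha_i(x_i)$ be admissible. A sequence of at most $R_0$ stages, each depending on one digit only, maps $Y+w$ to $Y+\delta^{-h}\big(w+\delta^{R_0}\prod\alpha_i(x_i)\big)$ for $w=O(\delta^{R_0})$, where $h\le R_0$.
\end{lemm}
\begin{proof}
One factor needs one sweep. Suppose that $\Pi_g(x)=Y+\delta^{-h}(x-Y+g)$ is available for products $g$ of fewer factors. Rotate the string so that the new digit is first, and let $a$ be a function of it. Two more stages give $\Pi_{g,a}(x)=(1+a)\Pi_g(x/(1+a))$. With $g'=-\delta^{-h}g$ and $a'=-\delta^{-h}a$, one computes
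\[\Pi_{g',a'}\circ\Pi_{g,a}(Y+w)=Y+\delta^{-2h}\big(w+(1+\delta^{-h})ag\big).\]
Take $a$ and $g$ divisible by a high enough power of $\delta$, and absorb $(1+\delta^h)^{-1}$ in $a$. Here and below, power series in small quantities are truncated with negligible error.
\end{proof}

\subsection{Ordinary states}
An \emph{ordinary state} is a triple $(s,t,\Lambda)$. It has a \emph{fast counter} $s\in\Z/3L_1$, a \emph{slow counter} $t\in\Z/3L_2$, and a \emph{label} $\Lambda$, an integer with $q-4$ digits in base $B$. A counter of period $3L$ is stored in two registers, which run by unit steps along the three \emph{sides} of the triangle $(0,0),(L,0),(0,L)$. On each closed side they are affine functions of the counter. So a state has $q$ registers $x_1,\dots,x_q\ge0$. Its excursion is given by $n_{2i}=x_i$ and $n_{2i-1}=-x_i$. Then $|n|=0$, and the leading term of rank $i$ in $V$ is a constant times $\lambda^{x_i}$.

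Let $r,r'>D+1$ be distinct primes, and let $\omega,\omega'$ be primitive roots of unity of these orders. The lengths $L_1,L_2$ will be odd multiples of $rr'$.

The \emph{carry} of a counter is $+1,-1,+1,\dots,+1$ on the steps of side 1, and $0$ on sides 2 and 3. The successor of $(t,\Lambda)$ is obtained by increasing $t$ and adding its carry to $\Lambda$. The successor of $(s,t,\Lambda)$ is obtained by increasing $s$ and replacing $(t,\Lambda)$ by its successor, its predecessor or itself, according to the carry of $s$. A turn of $s$, called a \emph{row}, advances $(t,\Lambda)$ by one step. A turn of $t$, called a \emph{block}, advances $\Lambda$ by one. The purpose of this rule is that, along a side of a counter, the slower registers have period at most $2$.

Each block will apply a \emph{gate} $g(\Lambda)$, determined by its initial label through a fixed \emph{table} (\S\ref{sec:table}). A number of labels, bounded independently of $B$, are declared \emph{exits}. On the input $V(n)+w$ the program proceeds as follows.
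\begin{enumerate}[(P1)]
\item For $i=q,\dots,1$, it reads the leading digit $a_i\lambda^{x_i}$ and writes $x_i$. It subtracts the other terms of rank $i$ by Lemma \ref{product}. If $i>1$, it moves the known registers just behind the leading term of rank $i-1$, and shifts this term to the front.
\item It replaces the state by its successor, passing only carries from $s$ to $t$ and from $t$ to $\Lambda$. From now on $(s,t,\Lambda)$ is the new state and $n'$ its excursion.
\item It writes a working copy of $(t,\Lambda)$. Far behind it, it writes a digit $\varphi$, equal to $\omega^s$ if the step was on side 3 and to $0$ otherwise. Behind $\varphi$ it writes the digits $\omega'^s(x_i+1)$, those of $s$ first. The stage reading $s$ writes $\varphi$, and passes on only $s\bmod r'$.
\item It consumes the working copy to compute the gate $g=g(\Lambda-1)$, using two lookups in the table. If $1\le t\le L_2$ it takes the gate $z$ instead. It leaves $(g,t)$ just in front of $\varphi$.
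\item A lookup at the address $(g,t,\varphi)$, the \emph{memory}, adds $\varphi^{-1}\delta\,c(g,t)$ units to the remainder, or nothing if $\varphi=0$. The address is then erased.
\item It reads $s$, adds $c_s$ units to the remainder, and restores the registers. It tests whether $\Lambda$ is an exit and, only in that case, whether $t=s=0$.
\item It adds $X(n')$ by Lemma \ref{product}, and erases the registers.
\end{enumerate}
The constants $c_s$ and $c(g,t)$ are defined in \S\ref{sec:err}. The total slope is a power $\delta^{-H}$, the same for all states. Put $w_0=\theta^{2q}\delta^H/K$. The \emph{unit} is $Kw_0^2$ at the input; it is transported by the slopes, and equals $\theta^{2q}w_0$ at the output. Thus the program is
\begin{equation}\label{round}
V(n)+Kw_0^2\,y\ \longmapsto\ X(n')+\theta^{2q}w_0\big(y+c_s+\varphi^{-1}\delta c(g,t)\big),
\end{equation}
and an excursion acts on $y$ approximately by squaring.

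We choose $R$ larger than the number of stages and than the total of the shifts, not counting the shifts of about $2J$ places in (P1). This depends only on $q$ and $E$. Since $\theta^{1/400}=\delta^{10R}$, all remainders are as small as required. Apart from the three lookups, each stage has $O(B)$ pieces.

\subsection{Special states}
A \emph{channel} is a sequence of additional pieces, one in each stage, at unused centres. It adds one affine branch to the program.

We use \emph{special states} $n^{(s)}$, $s\ge1$, with $n^{(s)}_{2q}=-s$. The first stage distinguishes them from one another and from ordinary states. The remaining data of $n^{(s)}$ form its \emph{type}: a point $(n_1,\dots,n_{2q-1})$ in a large fixed cube, at most one lengthening of $n_2$, and a weight $\rho\in\{1,2\}$. The types form a periodic sequence in which any two types occur consecutively. Ordinary states have weight $1$. A channel \emph{from $n$ to $n'$ with constant $c$} is the map
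\[V(n)+\rho^2Kw_0^2\,y\ \longmapsto\ X(n')+\rho'\sigma^{-|n'|}\theta^{2q}w_0\,(y+c).\]
We apply the factor $\rho^{-2}$ at the first stage, and the factor $\rho'\sigma^{-|n'|}$ and the constant at the last. All these channels cross the memory in one common piece, at the digit $s$ behind its centre, and with the same unit.

A \emph{chain} is an interval of special states joined by such channels. The program contains the following disjoint chains.
\begin{itemize}
\item An \emph{entry chain}. A channel from the piece centred at $V_*$ leads to it, and it ends at the ordinary state $(0,0,0)$.
\item For each exit $\Lambda$ but the last, a \emph{measuring chain}. The remainder is diverted to it when the test in (P6) succeeds, and it ends at $(0,0,\Lambda)$.
\item For the last exit, a \emph{final chain}, whose last channel has output near $X_*$.
\item One special state with a channel to itself, with constant $0$.
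\end{itemize}

\subsection{Levels}
Among the gates are translations $z+v$, one for each element $v$ of a list of \emph{cells}. The value of a cell enters the program only through the memory constants $c(z+v,t)$. The cells hold two parameters $P^\circ,P^+$, the auxiliary constants, and the \emph{Newton variables} of \S\ref{sec:words}. Small entries are stored as they are. Quantities of order $1$ are stored multiplied by $\delta$.

\begin{defi}\label{level}
The map $f$ \emph{has level $k$} if there are charts with parameter $P$, a program built from some $\hat P$ and some cell values, and holomorphic maps $\Phi_1,\Phi_2,\dots$ on the pieces of its stages, with composition $\Phi$, such that:
\begin{enumerate}[(L1)]
\item Where $\Phi\circ\pi$ is defined and has modulus less than $1$, there is a map $\Psi$, locally an iterate of $f$, with $|\Psi-\iota\circ\Phi\circ\pi|\le\eta^{100}$ and $|\det D\Psi|\le\eta^{200}$.
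\item Each $\Phi_i$ is within $\eta^{30}$ of its stage. For the memory, $\eta^{28}$ suffices.
\item $|P-\hat P|\le\eta^{25}$.
\item $|P^\circ-\hat P|\le\eta^{28}$ and $|P^+-U(P,\hat P)|\le\eta^{26.5}$. The other cells are within $\eta^{28}$ of the values that go with this program.
\end{enumerate}
\end{defi}

\begin{prop}\label{main}
If $m_0$ is large and $f$ has level $0$, with charts, principal entries and auxiliary constants close enough to those of the model, then $f$ has every level.
\end{prop}

\section{Cancellation of the errors}\label{sec:err}
Assume that $f$ has level $k$. In this section we compose the one-dimensional maps $\Phi$ and $F_n$. All partial compositions have first and second derivatives $O^*(1)$ on the discs considered. So a product of two errors from (L2)--(L4) is negligible.

A sequence is \emph{tame} if it is a combination of sequences $t^a\zeta^t(\sigma^{a'}\lambda^{a''})^t$, where $\zeta$ is a root of unity. We require the order of $\zeta$ and the integers $a,a',a''$ to be bounded independently of $j,L_1,L_2,B$. A true multiplier contributes $\lambda^t(1+t\Delta\lambda/\lambda)$ up to a negligible error, and this is tame.

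\paragraph{Use of Lemma \ref{filter}}
We apply this lemma to spaces of polynomials of bounded degree with tame coefficients, with $N=D$. For $\K$ we take the algebraic closure of $\Q(\sigma,\lambda)$, or of $\Q(\sigma,\lambda,\xi)$ when the target is $\xi^{\pm1}u$. In the second case the constants are Puiseux series in $\xi$, with some denominator $N_0$. We put $\xi=\gamma_i^{N_0}$ or $\gamma_i'^{N_0}$. Their poles, and those in the estimates of the word, have orders independent of $j$. We take $j$ divisible by $N_0$ and so large that they are all $O(\delta^{-1/100})$. Dilations by $\delta^{\pm1}$, $\delta'^{\pm1}$, $\delta_+^{\pm1}$, $\delta_+'^{\pm1}$ are obtained by repeating these words.

All such words attain their targets up to negligible errors when $|e|,|u|=O(\delta^{1/2})$. By submersivity, targets may also depend on small quantities, and the constants are then truncated power series in them. Their coefficients are holomorphic near the base point, since $\sigma,\lambda$ are algebraically independent there. We choose $L_1,L_2$ large enough for the words below, and pad with identity words.

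\subsection{Rows}
Call a stage \emph{fast} if it reads a register of $s$. Let $y$ be the remainder, in units, just after $c_s$ is added. A \emph{step} is the map from one such moment to the next.

Suppose first that the fast stages have no error. A step then has a critical point $y_*=O^*(\eta^{25})$, which depends only on its initial state. Indeed it is determined by (P6), (P7) and the excursion, and
\begin{equation}\label{ystar}
y_*=\Delta X(n)/(\theta^{2q}w_0)+O^*(\eta^{30}).
\end{equation}
We use $y-y_*$ as coordinate, and still call it $y$.

Fix a side of $s$. A stage which is not fast is visited in a piece that depends only on $s\bmod 2rr'$, at distance $O(\delta)$ from the centre; for lookups, rescale by $\delta^{\nu-1}$. Its error can thus be replaced by a Taylor polynomial of degree $D$. The argument of this polynomial is, up to a negligible error, a polynomial of bounded degree in $y$, the registers, $\omega^{\pm s}$, $\omega'^s$ and the monomials of Proposition \ref{expansion}. The same applies to $y_*$ on the closed side. Hence the steps are
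\[y\mapsto y^2+c_s+h_s(y),\qquad h'_s(0)=0,\]
up to negligible errors, with tame coefficients of size $O(\delta^{1/2})$. Here $h$ includes $\kappa_n$, the effect of $P-\hat P$, and the term added by the memory.

On side 3, let $e_*$ be the coefficient of the sequence $\omega^{-s}$ in $h_s(0)$. We claim that
\begin{equation}\label{signal}
e_*=\delta\,\tilde c(g,t)+O^*(\eta^{50}),\qquad\tilde c(g,t)=c(g,t)+O^*(\eta^{28}),
\end{equation}
where $\tilde c$ \emph{depends only on $(g,t)$, and not on the label}. To first order, $h_s(0)$ is the memory term plus a sum of separate contributions. Those from outside (P3)--(P5) do not involve $\omega$. Those of (P3) and (P4) are polynomials of degree at most $D<r-1$ in $\varphi=\omega^s$, so they do not contain $\omega^{-s}$. In (P5) the label is present only in digits multiplied by $\omega'^s$. Every term involving it has a factor $\omega'^{as}$ with $1\le a\le D<r'$. This proves \eqref{signal}.

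We now choose the $c_s$ by Lemma \ref{filter}$(\alpha)$, with the targets $u$ on side 1, $u^2/\delta$ on side 2, and $u+e_*$ on side 3. In the coordinate $x$ given by $y=1+\delta x$, a row is then $x\mapsto x^2+\tilde c(g,t)$. Restoring the errors of the fast stages, it becomes
\begin{equation}\label{row}
x\mapsto x^2+\tilde c(g,t)+H_t\big(x,c(g,t)\big)+O^*(\eta^{50}),
\end{equation}
where $H_t=O^*(\eta^{30})$ is linear in these errors, and holomorphic for $|x|,|c|\le|\delta|^{-1/4}$.

\subsection{Blocks}
Consider a block whose two labels are not exits. The pieces visited by the fast stages are the same in all its rows. These stages never see the address, which exists only during (P4) and (P5). So $H_t$ depends on $t$ only through the registers and the monomials of Proposition \ref{expansion}. Expand as above, also expanding the derivatives of the later steps in the coefficients of $\kappa_n$. We find that, on each side of $t$, the function $H_t$ is a polynomial of bounded degree with tame coefficients, up to a negligible error for $|x|,|c|=O(\delta^{-1/100})$.

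At $x=0$ the row passes through a critical point on side 2 of $s$, and earlier errors have no first order effect. After this passage $(t,\Lambda)$ does not change. Thus $H_t(0,\cdot)$ is a polynomial determined by the \emph{final} state of the row. Denote it by $v_t$; the same formula defines $v_{t-1}$ at the initial state, and these sequences are tame on closed sides. Change coordinates at each such state by $x\mapsto x+v(x)$. This replaces $H_t$ by
\[H_t(x,c)+2x\,v_{t-1}(x)-v_t(x^2+c),\]
which vanishes at $x=0$. As the change depends only on the state, consecutive blocks use the same coordinate where they meet.

So Lemma \ref{filter}$(\beta)$ applies. Put $x=1+\delta z$. We choose $c(g,t)$ so that sides 1 and 3 give the identity, independently of $g$, and side 2 gives $z\mapsto g(z)$. Our gates are the basic gates, the gates $z+v$ of the cells, and
\[w^{\pm1}z\qquad\text{for }w\in\{\delta,\delta',\delta_+,\delta'_+\}.\]
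For $z+v$, the constants are polynomials of degree at most $D$ in $v$. Only the errors $\tilde c-c$ remain, and we have proved:

\begin{prop}\label{blocks}
A block with gate $g$ acts by $z\mapsto g(z)+e_g(z)+O^*(\eta^{50})$. The function $e_g=O^*(\eta^{28})$ depends only on $g$. It is holomorphic where $|z|$ and, for a dilation, $|g(z)|$ are at most $|\delta|^{-1/4}$. A block which begins or ends at an exit has an additional error $O^*(\eta^{30})$.
\end{prop}

\subsection{Exact operations}\label{sec:exact}
Truncate the $e_g$ at degree $D$. A polynomial change of $z$ of size $O^*(\eta^{28})$ removes the error of $z+1$, by solving a difference equation. Its constant term can be chosen so that $iz$ fixes $0$. The image of $0$ by the gate $z+v$ is the value \emph{read} from the cell; it differs from the stored value by $O^*(\eta^{28})$. From now on $v,P^\circ,P^+$ denote read values. We are in the setting of Lemma \ref{rigid}, with degree $2D+2$. We take its order $N$ so large that the $N$-th powers of all small entries are negligible.

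Call a map \emph{exact} if a word in the gates realizes it, with negligible error, for $z$ no larger than the small entries. Then $2z$, $z^2$ and the translations by integer polynomials in the cells, without constant term, are exact.

Let $w$ be $\delta$ or $\delta'$, computed from $P^\circ$ or from $P^+$. Let $G,C$ be the corresponding faulty gates $w^{-1}z,wz$. The maps $G(wz)$ and $C(z)/w$ are within $O^*(\eta^{25})$ of the identity, with errors that are polynomial up to negligible terms. Inserting the exact maps $z,z+w,2z$ between $C$ and $G$ gives the letters of Lemma \ref{rigid}$(ii)$. So these two errors can be cancelled, and $w^{\pm1}z$ are exact.

Call a small number \emph{computable} if translation by it is exact, and call the length of the word its \emph{cost}. Costs add under sums. By Lemma \ref{rigid}$(i)$, opposites and products are computable, at a bounded multiple of the costs. Conjugating by $wz$ divides by $w$, provided the quotient is small. The divisions we nest will have product at least $|\theta|^{C_q}$, so the errors remain negligible.

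Finally put $z=\tau\mathsf x$, where $\tau$ is a sufficiently large power $\theta^{C_q}$, computed from $P^\circ$. On all the ranges $|\mathsf x|=O^*(1)$ needed below, the maps
\begin{equation}\label{ops}
\mathsf x\mapsto\mathsf x^2,\qquad\mathsf x\mapsto\mathsf x/\delta_+,\qquad\mathsf x\mapsto\mathsf x+c\quad(\tau c\text{ computable})
\end{equation}
are exact. Here $\delta_+$ is computed from $P^+$.

\subsection{Chains}
\begin{prop}\label{chains}
There is a vector $\mu=P-\hat P+O^*(\eta^{28})$ with the following property. Let $\mathcal L$ be a linear form whose coefficients are admissible multiples of a large enough power $\theta^{C_q}$. Admissible constants can be chosen so that a measuring chain acts on $y=1+O(\delta)$ as the translation by $\mathcal L(\mu)$, up to $O^*(\eta^{30})$. The vector $\mu$ is the same for all chains. The entry and final chains can be made to act as the identity, up to $O^*(\eta^{28})$.
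\end{prop}
\begin{proof}
Ignore the errors of all stages but the memory, at a cost $O^*(\eta^{30})$. Centre the coordinate of each special state at its critical point. The steps from $n=n^{(s)}$ to $n'=n^{(s+1)}$ are then $y^2+c+h_s(y)$, with $h_s'(0)=0$, for a single tame sequence $h$ common to all chains. To first order,
\[h_s(0)=\frac{\Delta V(n)}{\rho^2Kw_0^2}-\frac{\sigma^{|n'|}\Delta X(n')}{\rho'\theta^{2q}w_0}+\varepsilon_0(s),\]
where $\varepsilon_0=O^*(\eta^{28})$ is a polynomial coming from the memory.

An exponential polynomial with bases $\sigma^{a'}\lambda^{a''}$ is determined by its restriction to an arithmetic progression. All pairs of types occur. So varying $\rho$ and $\rho'$ separates the three terms. Interpolation on the cube then expresses every coefficient of the exponential polynomials $\Delta V$ and $\Delta X$ as a linear form in $h$. This gives the variations of the coefficients of $V$ and $X$. The term in $n_{2q}\lambda^{n_{2q}}$ gives $\Delta\lambda$, since $a_q\ne0$. Comparing the leading terms of rank $1$ with and without lengthening gives $\Delta\gamma_i/\gamma_i$.

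In the coefficient of $y^2$, the monomials of $\kappa_n(0)$ are not constant. The part with no exponential factor is
\[\Delta K/K-4q\,\Delta\theta/\theta+2|n|\,\Delta\sigma/\sigma+\varepsilon_1(s),\]
with a polynomial $\varepsilon_1=O^*(\eta^{28})$, and a lengthening adds $-2j\Delta\gamma_i'/\gamma_i'$. This gives $\Delta\sigma$, $\Delta\gamma_i'$ and $\Delta K$. Altogether we get a vector $\mu$, linear in $h$, with coefficients $\theta^{-C_q}$ times admissible numbers, and $\mu=P-\hat P+O^*(\eta^{28})$.

At the two ends of a chain the centred coordinates of ordinary and special states differ by translations. By \eqref{ystar}, these are linear forms in $h$ with admissible coefficients, up to $O^*(\eta^{30})$. Apply Lemma \ref{filter}$(\alpha)$ to the translation by $\mathcal L(\mu)$ minus these forms. The entry chain is treated in the same way. For the final chain, the last excursion is used at $y\approx1$. Its germ is an element of $\G$, whose inverse we include in the target. The first channel of the entry and the last channel of the final chain contribute $O^*(\eta^{28})$.
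\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:proof}
\subsection{Words for the stages}\label{sec:words}
We now spell the program of level $k+1$, for the parameter $\hat P_+:=P^+$, with the operations \eqref{ops}. In this subsection we drop the subscript $+$.

\begin{lemm}\label{words}
A stage with $n$ pieces is realized, up to a negligible error, by a word of length $O(n^2)$ in squarings, admissible translations and divisions by $\delta$.
\end{lemm}
\begin{proof}
Suppose that we prescribe admissible $D$-jets at the centres, whose slopes have nonzero reduction. Apply Lemma \ref{interp} to the reductions, and then the implicit function theorem. This gives a word of length $O(n)$, which we call a \emph{move}. The translation constants which are not solved for are declared auxiliary.

Fix a quadratic word $W=x+O(x^{D+1})$ with $m$ squarings, and take $j$ divisible by $2^m-1$. For $\xi=\gamma_i$ or $\gamma_i'$, the map $\xi^{2^m}W(x/\xi)$ is a quadratic word with admissible constants. On the piece centred at $0$ it equals $\xi^{2^m-1}x$ up to a negligible error. Elsewhere its reduction is $x^{2^m}$. Placed between two moves, it contracts any chosen piece by $\xi^{2^m-1}$ and is the identity on the others.

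Repeating this produces the monomial factors in all slopes, after we write them with a common factor $\delta^{-h}$. One more move sends the centres to $\delta^h\beta_p$ with the remaining slopes. Then we divide by $\delta^h$.
\end{proof}

Lookups are realized one address at a time. For each digit $d$ of the address, a stage \emph{opens} the piece $d$: it expands it by $\delta^{-1}$ and translates the other pieces to standard unused places. The last opening just moves the chosen piece to $0$. Let $\mathcal R$ be the stage equal to $-x$ on this piece and to $x$ on the others. Then
\begin{equation}\label{kick}
\mathcal R\circ(x-\chi/2)\circ\mathcal R\circ(x+\chi/2)
\end{equation}
translates this piece by $\chi$ and fixes the others. The inverse stages \emph{close} the pieces in reverse order. Only $O(B)$ different stages are used, each with $O(B)$ pieces, and they do not depend on the contents of the lookup.

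\paragraph{Computing the constants}
All translation constants in these words, and all memory constants $c(g,t)$, are polynomials in small quantities, possibly divided by a monomial. Their degrees and numbers of terms are independent of $B$. List their coefficients, together with all intermediate quantities in their computation, including the Taylor coefficients of the intermediate jets of each move. We get a vector $\mathbf g$ of length $B^{O(1)}$. It is a regular solution of a system $\mathbf Q(\mathbf g)=0$ of quadratic equations with bounded integer coefficients, in which the principal entries and the auxiliary constants are given. Indeed moves are regular solutions of their jet equations, while the algebraic functions from Lemma \ref{filter} are simple roots of polynomials independent of $B$.

The Newton variables are the entries of $\mathbf g$ and of $\mathbf H=D\mathbf Q(\mathbf g)^{-1}$. By (L3) and (L4), the principal entries change by $O^*(\eta^{25})$ from one level to the next. For the new auxiliary constants we take the values read. So the cells give the new Newton variables up to $O^*(\eta^{25})$, and
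\[\mathbf g'=\mathbf g-\mathbf H\mathbf Q(\mathbf g),\qquad\mathbf H'=2\mathbf H-\mathbf H\,D\mathbf Q(\mathbf g')\,\mathbf H\]
give them up to a negligible error. By \S\ref{sec:exact}, all constants are therefore computable at cost $B^{O(1)}$.

There are $B^{O(1)}$ cells, and hence $B^{O(1)}$ addresses at which the memory is nonzero. All these exponents are absolute. So there is an \emph{absolute} integer $\nu_0$ such that, for large $B$, the following have fewer than $B^{\nu_0-1}$ gates: each opening, closing or translation of the table, and the whole program without its two table lookups. We also require the number of gates to be less than $B^{\nu_0}$.

\paragraph{Writing the new memory}
In the new cells we write $\hat P_+$, the auxiliary constants, and $(\mathbf g',\mathbf H')$. In the place of $P^+$ we want
\begin{equation}\label{newcell}
P^{++}=U\big(U(P^\circ,P^\circ),P^+\big)+\mathcal D\mu,
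\end{equation}
where $\mathcal D$ is the derivative at $\hat P$ of $P\mapsto U(U(P,\hat P),U(\hat P,\hat P))$. The first term is computable. The second changes a number of memory constants that is independent of $B$. Up to negligible errors, each changes by a linear form in $\mu$ whose coefficients are functions of $\hat P$.

We make each such change by an additional word \eqref{kick}, whose two translations are performed by measuring chains. A translation of $\mathsf x$ by $\chi$ is a translation of $y$ by a multiple of $\tau\chi$, so Proposition \ref{chains} applies. The exits are placed at these points of the word. They are surrounded by identity words, counted as part of the memory. Thus the errors $O^*(\eta^{30})$ of the chains and of the adjacent blocks affect the new memory only.

\subsection{The table}\label{sec:table}
It remains to define $g(\Lambda)$ so that the successive gates spell the whole program, including its table. Put $\nu=\nu_0+3$ and $[B]=\{0,\dots,B-1\}$. The table is a map $T\colon[B]^\nu\to[B]^\nu$; its lookup writes $T(\mathbf a)$ behind the address $\mathbf a$. We name the gates by elements of $[B]^\nu$. Write the label, most significant digits first, as
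\[\Lambda=(m,\mathbf a,i,\mathbf p)\in[B]\times[B]^\nu\times[B]\times[B]^{\nu_0}.\]
This fixes $q=\nu+\nu_0+6$, an absolute constant.

Cut the word of the program at its measuring chains and at the ends of its two table lookups. Add an identity word at the end. The resulting \emph{sections} are numbered by $m$; their number is independent of $B$. Exits are labels of the form $(m,0,0,0)$. To $(m,\mathbf a,i)$ we associate a digit $d$ and a word $W_{m,i,d}$.
\begin{itemize}
\item If section $m$ is a table lookup and $i<3\nu$, then $d$ is the digit in position $i$ of the string formed by $\mathbf a$, $T(\mathbf a)$ and $\mathbf a$ reversed. The word is the corresponding opening, translation writing one digit, or closing.
\item In any other section, $d=0$ if $\mathbf a=0$ and $d=1$ otherwise. The word $W_{m,0,0}$ is the whole section.
\item All remaining words are the identity, with $d=0$ where it is not yet defined.
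\end{itemize}
Pad every word to length $B^{\nu_0}$ by Lemma \ref{rigid}. In (P4) the program looks up $T(\mathbf a)$, selects $d$, and takes $g(\Lambda)=T(m,i,d,\mathbf p)$. The stages which make this selection do not depend on $T$, and neither does any word $W_{m,i,d}$. We may therefore \emph{define}
\[T(m,i,d,\mathbf p)=\text{the gate in position }\mathbf p\text{ of }W_{m,i,d}.\]
As $\Lambda$ increases, the gates now spell the program. The choices respect the order \eqref{order}: the number of stages does not depend on the sizes of the alphabets or on the number of channels, and only the words of \S\ref{sec:words} grow with $B$.

\subsection{Proof of Proposition \ref{main}}
Let $\Psi_+$ be the composition of the maps $\Psi$ and the excursions along the whole sequence of states, from the entry channel to the last channel. We choose the slopes and offsets of these two channels according to $y=1+\delta(1+\delta\tau\mathsf x)$, with $\tau$ evaluated at $\hat P$. We do this so that, in the absence of errors, $\mathsf x$ is the coordinate \eqref{rescale} at both ends.

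We first check that $\Psi_+$ is one-dimensional to the required accuracy. Each occurrence of $\Psi$ is used on a strip $\pi^{-1}(\text{disc})$, on which $\Phi$ is nearly affine. Use the first component of $\Psi$ and the vertical coordinate as coordinates on this strip. By the Jacobian bound in (L1), the second component of $\Psi$ varies by $O^*(\eta^{200})$ when the first is fixed. So $\Psi$ is within $O^*(\eta^{200})$ of a function followed by a curve. These are within $O^*(\eta^{100})$ of $\Phi\circ\pi$ and $\iota$, and such changes do not affect \S\ref{sec:err}. Cutting the resulting composition between the words of the stages gives
\[\Psi_+=\iota_+\circ\Phi_+\circ\pi_+ +O^*(\eta^{200}).\]
Also $|\det D\Psi_+|\le\eta^{400}$. This is (L1).

By \S\ref{sec:exact} and \S\ref{sec:words}, the new stages have errors $O^*(\eta^{50})\le\eta_+^{30}$. The new memory has error $O^*(\eta^{30})\le\eta_+^{28}$. This is (L2).

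The translations $y_*$ are cancelled by the entry and final chains. The other coordinate changes of \S\ref{sec:err} are $O^*(\eta^{28})$. So $\pi_+,\iota_+$ are within $O^*(\eta^{28})$ of \eqref{rescale}, and Cauchy estimates give
\[P_+=U(P,\hat P)+O^*(\eta^{28}).\]
Hence $|P_+-\hat P_+|\le\eta^{26.5}+O^*(\eta^{28})\le\eta_+^{25}$, which is (L3). Taylor's formula in \eqref{newcell} gives
\[P^{++}=U\big(U(P,\hat P),\hat P_+\big)+O^*(\eta^{28})=U(P_+,\hat P_+)+O^*(\eta^{28}).\]
As $26.5\times1.037<27.5$, this gives (L4).

The normalized charts, the principal entries and the auxiliary constants change by $O^*(\eta^{25})$ at each level. These changes have a small sum when $m_0$ is large. The Cauchy estimates require only a summable shrinking of $Z$. So all constants are uniform in $k$. \qed

\subsection{The first level, and the sinks}\label{sec:start}
In the model take $\pi=(x-3)/\theta$ and $\iota(x)=(4\lambda,4)+\sigma^{-2qM}\theta^{1/2-2q}x\,(1,1)$. Let $\hat P$ be their parameter, give the cells their exact values, and let $\Phi$ be the program without errors. It is affine on each of finitely many convex sets with disjoint closures. These correspond to small sets of values $x_1$ near $3$. We extend $p$ so that orbits, which satisfy $x_{i+1}=p(x_i)-bx_{i-1}$, realize $\iota\circ\Phi\circ\pi$.

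On each of these sets let $p$ be affine with a very large slope $\Omega$, sending it into its own distant disc. On that disc let $p$ be affine with slope $a$. Then
\[x_3-bx_2=\big((a-b)\Omega-b\big)x_1-(a-b)b\,x_0+\text{const}.\]
So $x_3-bx_2$ can be made any prescribed affine function of $x_1$, up to $O(1/\Omega)$.

All branches then follow a common sequence of disjoint discs, with centres $z_3,\dots,z_n$, on which $p(x)=(1+b)x+\text{const}$. Put $z_2=0$, $z_n=4$ and $z_{n+1}=4\lambda$, and choose the other centres far away. We pick the constants so that $\xi_i=x_i-z_i$ satisfies $\xi_{i+1}=(1+b)\xi_i-b\xi_{i-1}$. Then $\xi_{i+1}-b\xi_i$ is conserved, and $\xi_{i+1}-\xi_i$ is multiplied by $b$ at each step. For large $n$, the last disc can be taken small, and $(\xi_{n+1},\xi_n)$ is as close as we wish to $(1,1)(\xi_3-b\xi_2)/(1-b)$. For $\Omega$ and then $n$ large, we obtain (L1) with strict inequalities.

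The function $p$ is now holomorphic near a finite union of disjoint convex compact sets. By Runge's theorem it is a uniform limit of polynomials there. Let $f_0$ be the H\'enon map of a good enough approximation, and let $\mathbb B$ contain all orbit segments used. Condition (L1) concerns finitely many iterates, and $P$ depends continuously on $f$. So every holomorphic $f$ close to $f_0$ on $\mathbb B$ has level $0$, with the same charts and the same program. By Proposition \ref{main}, it has every level.

At level $k$, consider the special state $n$ with a channel to itself. On the set
\[\{z\in Z:\ |\pi(z)-V(n)|<\tfrac14|\rho^2Kw_0^2|\},\]
which is biholomorphic to a bidisc, apply $\Psi$ and then the excursion $n$. The rescaled coordinate $\pi$ is squared, up to a small error, and the vertical coordinate is sent close to $2$. The bidisc is thus mapped into a compact subset of itself. By the Schwarz lemma it contains an attracting fixed point of this return map. The orbit of this point stays near the saddle for $M-O(1)$ consecutive iterates and then leaves, so its least period tends to infinity with $k$. Hence $f$ has infinitely many sinks. \qed

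\appendix
\section{Proof of Proposition \ref{expansion}}\label{app}
Straighten the local invariant manifolds and linearize $f$ on them. Then $f=(\sigma xe^{g_1},\lambda ye^{g_2})$ with $g_i(0)=0$. Suppose that the $g_i$ are divisible by $(xy)^m$. A change of coordinates $(xe^{u_1},ye^{u_2})$ makes them divisible by $(xy)^{m+1}$. Here $u_i$ is $(xy)^m$ times the sum of a function of $x$ and a function of $y$. It is found by dividing Taylor coefficients by $\sigma^{m+a}\lambda^m-1$ and $\sigma^m\lambda^{m+a}-1$, with $a\ge0$ and $m+a>0$. For fixed $m$ these numbers stay away from $0$ near the model. So we reach any finite order $m$, in coordinates depending continuously on $f$.

During a passage, $xy=O(|\sigma\lambda|^M)$. For $m$ large we may therefore replace $f$ by its linear part, with an error $O(\eta^{200})$.

Put $u_i=\sigma^{-M-n_i}$ and $t_i=\lambda^{M+n_i}$. Passage $i$ goes from $(u_ix_i,y_i)$ to $(x_i,t_iy_i)$. By transversality, the homoclinic transition can be written
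\[x_i=A(u_{i+1}x_{i+1},t_iy_i),\qquad y_{i+1}=A'(u_{i+1}x_{i+1},t_iy_i),\]
where $\partial_1A$, $\partial_2A'$ and $A'$ are nonzero at the origin. The curve $\iota$ gives $y_1$ as a function of $u_1x_1$. By the implicit function theorem, the whole excursion is a holomorphic function of $x_{2q}$ and of the $u_i,t_i$, regarded as independent variables. Its final $\pi$-coordinate has a nondegenerate critical point in $x_{2q}$. This defines $X$ and $V$.

These functions are holomorphic when $|t_{2q}|\lesssim|\theta|^{99/100}$, when $|u_1|\lesssim|\theta|^{1/2}$, and when the other variables lie in fixed small discs. There $X=O(1)$ and $V=O(\theta^{-1/100})$. The derivative of $u_1x_1$ with respect to $x_{2q}$ is $\prod u_i$ times a unit. So the displacement $\sigma^{-|n|}\theta^{2q}w$ moves $x_{2q}$ by a unit times $\theta^{1/2}w$. This gives the form of $F_n$, holomorphically for $|w|\lesssim|\theta|^{-1/200}$, with $K\ne0$.

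If $t_h=0$, then $V$ does not depend on the other variables of index at most $h$. Hence every nonconstant monomial of rank $i$ in $V$ is divisible by $t_{2i}\cdots t_{2q}$. The coefficient of this product is $\theta^{-1}$ times a nonzero number. Indeed it is the product of $A'(0)$, a power of $\partial_2A'(0)$, and the derivative of $\pi$ across the fold. Cauchy estimates on the above polydisc show that every other coefficient gains a factor $\theta^{1/200}$. They also allow truncation at a degree depending only on $q$ and $E$. The constant terms of $V$ and $X$ are $O(\theta)$ by the definition of charts. \qed

\begin{thebibliography}{DRS12}
\bibitem[BMP]{BMP} M.~Benedicks, M.~Martens and L.~Palmisano. Newhouse laminations. arXiv:1811.00617.
\bibitem[Be16]{Be16} P.~Berger. Generic family with robustly infinitely many sinks. \emph{Invent. Math.} 205 (2016), 121--172.
\bibitem[Be17]{Be17} P.~Berger. Emergence and non-typicality of the finiteness of the attractors in many topologies. \emph{Proc. Steklov Inst. Math.} 297 (2017), 1--27.
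\bibitem[BB26]{BB26} P.~Berger and S.~Biebler. $C^\infty$-Kolmogorov typicality of maps exhibiting infinitely many sinks. arXiv:2612.43810.
\bibitem[BCP]{BCP} P.~Berger, S.~Crovisier and E.~Pujals. Germ-typicality of the coexistence of infinitely many sinks. arXiv:2103.16697.
\bibitem[BHC04]{BHC04} K.~Brown, A.~Harrow and I.~Chuang. Arbitrarily accurate composite pulse sequences. \emph{Phys. Rev. A} 70 (2004), 052318.
\bibitem[Bu97]{Bu97} G.~Buzzard. Infinitely many periodic attractors for holomorphic maps of 2 variables. \emph{Ann. of Math.} 145 (1997), 389--417.
\bibitem[DL15]{DL15} R.~Dujardin and M.~Lyubich. Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$. \emph{Invent. Math.} 200 (2015), 439--511.
\bibitem[DRS12]{DRS12} B.~Durand, A.~Romashchenko and A.~Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} 78 (2012), 731--764.
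\bibitem[G\'a86]{Ga86} P.~G\'acs. Reliable computation with cellular automata. \emph{J. Comput. System Sci.} 32 (1986), 15--78.
\bibitem[GK07]{GK07} A.~Gorodetski and V.~Kaloshin. How often surface diffeomorphisms have infinitely many sinks and hyperbolicity of periodic points near a homoclinic tangency. \emph{Adv. Math.} 208 (2007), 710--797.
\bibitem[MPT20]{MPT} M.~Martens, L.~Palmisano and Z.~Tao. Newhouse laminations of polynomials on $\C^2$. \emph{Internat. J. Math.} 31 (2020), 2050091.
\bibitem[MT26]{MT26} D.~Mints and D.~Turaev. High order tangencies, paratangencies, and universal dynamics. arXiv:2611.29561.
\bibitem[Ne74]{Ne74} S.~Newhouse. Diffeomorphisms with infinitely many sinks. \emph{Topology} 13 (1974), 9--18.
\bibitem[Pa00]{Pa00} J.~Palis. A global view of dynamics and a conjecture on the denseness of finitude of attractors. \emph{Ast\'erisque} 261 (2000), 335--347.
\bibitem[PT93]{PT93} J.~Palis and F.~Takens. \emph{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}. Cambridge University Press, 1993.
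\bibitem[TY86]{TY86} L.~Tedeschini-Lalli and J.~Yorke. How often do simple dynamical processes have infinitely many coexisting sinks? \emph{Comm. Math. Phys.} 106 (1986), 635--657.
\bibitem[Tu03]{Tu03} D.~Turaev. Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps. \emph{Nonlinearity} 16 (2003), 123--135.
\end{thebibliography}
\end{document}
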